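\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Discreteness is undecidable in the complex hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HdC}{\mathbf H^{2}_{\mathbb C}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bp}{{\bf p}}
\newcommand{\bq}{{\bf q}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
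\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that no algorithm decides whether finitely many matrices in ${\rm SU}(2,1)$ with Gaussian rational entries generate a discrete group. More precisely, for every recursively enumerable set $\cE$ of positive integers we construct a family of groups $\Gamma_\lambda$, with generators depending polynomially on $\lambda$, such that $\Gamma_n$ is discrete if and only if $n\notin\cE$. As a corollary, there is no computable bound on the length of the elliptic words needed to detect non-discreteness. The proof uses an explicit subgroup of the Gauss--Picard lattice whose Ford domain is locally modelled on those of the complex hyperbolic Riley slice. We also show that subgroup membership and geometrical finiteness are undecidable in this lattice.
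\end{abstract}
{\small AMS classification 22E40, 20F10, 32M15, 51M10}

\section{Introduction}

\subsection{Context and motivation}

This article is about the basic question on complex hyperbolic Kleinian groups: do given elements of ${\rm PU}(2,1)$ generate a discrete group? The question is usually asked for a slice, that is, a family of groups depending algebraically on a few parameters. The classical model is Riley's family of subgroups of ${\rm PSL}(2,\C)$ with two parabolic generators \cite{KS}. Riley's method \cite{Ril} was to search for a Ford domain, which proves discreteness, and at the same time for group elements that contradict it.

In ${\rm PU}(2,1)$ the answers found so far are remarkably simple. Goldman and Parker \cite{GP} and Schwartz \cite{S1} proved that an ideal triangle group is discrete exactly when the product of its three generators is not elliptic; see \cite{GoPr} for a recent short proof. Schwartz conjectured in \cite{S2} that two short words determine which $(p,q,r)$-triangle groups are discrete and faithful; see also \cite{PWX,LP}. In \cite{PW}, Parker and Will studied pairs of unipotent maps with unipotent product, and constructed Ford domains over an open region of this complex hyperbolic Riley slice. They conjectured that the commutator alone determines which of these groups are discrete and free. The boundary of their slice would then be piecewise smooth, unlike that of Riley's.

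One might hope that discreteness in ${\rm PU}(2,1)$ is always governed by words of controlled length, or at least that it can be decided by some refinement of Riley's method. We will show that both hopes fail.

\subsection{Main definitions and undecidability result}

We write ${\rm SU}(2,1;\Q(i))$ for the group of matrices in ${\rm SU}(2,1)$ with entries in $\Q(i)$. It contains no non-trivial scalar matrix, and so we also view it as a subgroup of ${\rm PU}(2,1)$.

\begin{defi}
A \emph{polynomial slice} is a family of groups $\Gamma_\lambda=\la\Gamma,X(\lambda)\ra$, $\lambda\in\R$. Here $\Gamma$ is a finitely generated subgroup of ${\rm SU}(2,1;\Q(i))$, and $X$ is a matrix with entries in $\Q(i)[\lambda]$ which lies in ${\rm SU}(2,1)$ for all real $\lambda$.
\end{defi}

A set of integers is \emph{recursively enumerable} if some algorithm lists its elements. Our main result is the following.

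\begin{theo}\label{thm-main}
Let $\cE$ be a recursively enumerable set of positive integers. There is a polynomial slice $\Gamma_\lambda=\la\Gamma,X(\lambda)\ra$, with $\Gamma$ discrete, such that for every integer $n\ge1$:
\begin{enumerate}
\item If $n\notin\cE$, then $\Gamma_n$ is discrete, is isomorphic to $\Gamma*\Z$, and has non-empty domain of discontinuity in $\partial\HdC$.
\item If $n\in\cE$, then $\Gamma_n$ contains an elliptic element of infinite order, and so is not discrete.
\end{enumerate}
\end{theo}

For example, there is a slice in which $\Gamma_n$ is discrete precisely when $n$ is prime. Taking $\cE$ to be recursively enumerable but not recursive gives:

\begin{coro}\label{coro-main}
There is a polynomial slice with the following properties.
\begin{enumerate}
\item No algorithm decides, given $n$, whether $\Gamma_n$ is discrete. In particular, discreteness is undecidable for finitely generated subgroups of ${\rm SU}(2,1;\Q(i))$, even when all generators but one are fixed.
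\item For every computable function $f$ there is an $n$ such that $\Gamma_n$ is not discrete, although no word of length at most $f(n)$ in its generators is elliptic of infinite order.
\end{enumerate}
\end{coro}

It follows that discreteness is also undecidable in ${\rm SL}(3,\C)$ and in ${\rm PU}(d,1)$ for every $d\ge2$.

\subsection{Subgroups of the Gauss--Picard lattice}

All our slices are built from a single subgroup $G$ of the Gauss--Picard lattice ${\rm SU}(2,1;\Z[i])$; see \cite{FFP} for this lattice. It is generated by
\begin{equation}\label{eq-gens}
A=\begin{bmatrix}1&-1+i&-1\\0&1&1+i\\0&0&1\end{bmatrix},\quad
B=\begin{bmatrix}1&1+i&-1\\0&1&-1+i\\0&0&1\end{bmatrix},\quad
R=\begin{bmatrix}0&0&-1\\0&-1&0\\-1&0&0\end{bmatrix}.
\end{equation}

\begin{theo}\label{thm-G}
The group $G$ is geometrically finite and has non-empty domain of discontinuity in $\partial\HdC$. It has the presentation
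\begin{equation}\label{eq-pres}
\bigl\la A,B,R\ :\ [A,[A,B]]=[B,[A,B]]=R^2=(AR)^3=(BR)^3=id\bigr\ra.
\end{equation}
\end{theo}

In Section \ref{sec-sym} we adjoin two antiholomorphic involutions to $G$, obtaining a group $\widehat G$ that contains $G$ with index four.

\begin{theo}\label{thm-diag}
Let $F$ be a free group of finite rank at least two, and let $a$ be an element of a basis of $F$. There are a finite index subgroup $L$ of $\widehat G$ and a surjective homomorphism $\psi:L\longrightarrow F\times F$ such that:
\begin{enumerate}
\item The preimage $\psi^{-1}(\Delta)$ of the diagonal $\Delta<F\times F$ is finitely generated.
\item Some power $U$ of the unipotent map $AB^{-1}$ lies in $L$ and satisfies $\psi(U)=(a,1)$.
\end{enumerate}
\end{theo}

This has consequences for groups that are known in advance to be discrete.

\begin{coro}\label{coro-lattice}
\begin{enumerate}
\item There is a finitely generated subgroup $H$ of ${\rm SU}(2,1;\Z[i])$ such that no algorithm decides whether a given matrix belongs to $H$.
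\item No algorithm decides whether a given finite subset of ${\rm SU}(2,1;\Z[i])$ generates a geometrically finite group.
\end{enumerate}
\end{coro}

\subsection{Ideas for proofs}

\paragraph{Proof of Theorem \ref{thm-G}.}
In the Ford domains of \cite{PW}, the isometric spheres form a chain in which each sphere has two neighbours. At the parameter $(\alpha_1,\alpha_2)=(0,\pi/4)$ of that paper, which is also covered by Will's bending construction \cite{Wi}, the two neighbours of a sphere lie in perpendicular directions and cut out disjoint ridges. There is therefore room for four neighbours. Using all four gives a net of spheres modelled on the Cayley graph of the integer Heisenberg group. This net still has disjoint ridges, and it does not cover $\partial\HdC-\{q_\infty\}$. The group $G$ is generated by two $\R$-Fuchsian modular groups, $\la A,R\ra$ and $\la B,R\ra$; compare the hybrids of $\C$-Fuchsian groups in \cite{PaW}.

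\paragraph{Proof of Theorem \ref{thm-diag}.}
A finite index subgroup of $\widehat G$ is generated by two triples of involutions, and maps onto the direct product of two real ideal triangle groups. The two triples fail to commute only by vertical Heisenberg translations. The difficulty is to produce infinitely many conjugates of these translations from finitely many elements. We choose $L$ so that the coset graph of $\ker\psi$ is a product of two graphs, and build this product outwards from its diagonal, one rectangle at a time. Each rectangle involves at most one new vertical translation, and provides a relation that determines it. The general scheme is that of Bestvina--Brady Morse theory \cite{BB}.

\paragraph{Proof of Theorem \ref{thm-main}.}
Mihailova's construction \cite{Mih} and Higman's embedding theorem \cite{Hi} turn Theorem \ref{thm-diag} into a finitely generated subgroup $H<G$ and a polynomial family $C(\lambda)$ with $C(n)\in H$ if and only if $n\in\cE$. We choose two loxodromic maps that differ by an irrational rotation, and whose dynamics take place in the same small open set $O$ of the domain of discontinuity of $G$. We conjugate the second by $C(n)$ and adjoin both to $H$. If $C(n)\in H$, we obtain the rotation. Otherwise $O$ and $C(n)O$ lie in different $H$-orbits, and Klein's ping-pong argument applies.

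\subsection{Further remarks}

\paragraph{Comparison with earlier work.}
Discreteness of two-generator subgroups of ${\rm PSL}(2,\R)$ can be tested by the algorithm of Gilman and Maskit \cite{GM}. Kapovich \cite{K2} proved that discreteness in ${\rm PSL}(2,\C)$ is undecidable for Blum--Shub--Smale machines, whose inputs are arbitrary real numbers. His proof uses the fractal boundary of the Maskit slice, and does not concern matrices with algebraic entries. Corollary \ref{coro-main} is undecidability in the sense of Turing.

Mihailova's theorem gives unsolvable membership problems in ${\rm SL}(4,\Z)$, which contains $F\times F$. No such product embeds in ${\rm PU}(2,1)$. Rips \cite{Rips} transferred decision problems to hyperbolic groups using homomorphisms with finitely generated kernel, and Theorem \ref{thm-diag} is a substitute for his construction. We also recall an observation, attributed to Agol, that versions of Rips's groups embed in real hyperbolic lattices of higher dimension. Finitely generated discrete subgroups of ${\rm PU}(2,1)$ that are not finitely presented were found by Kapovich \cite{K1}; their limit set is the whole sphere. For Theorem \ref{thm-main} it is essential that $G$ has a domain of discontinuity. We are not aware of an earlier undecidability result for subgroups of ${\rm PU}(2,1)$.

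\paragraph{Scope of the result.}
The hypothesis on $\cE$ cannot be weakened. In any polynomial slice, one can list the integers $n$ for which $\Gamma_n$ contains an elliptic element of infinite order, by examining all words. On the other hand, our groups have many generators, and we make no claim that they are free. Our results do not settle whether discreteness is decidable for two-generator groups, or whether being both discrete and free is decidable. They are compatible with the conjectures in \cite{S2,PW}.

\subsection{Organisation of the article}

Section \ref{sec-prelim} contains background material. We describe the isometric spheres of $G$ in Section \ref{sec-spheres} and prove Theorem \ref{thm-G} in Section \ref{sec-poincare}. Theorem \ref{thm-diag} is proved in Section \ref{sec-diag}, and Theorem \ref{thm-main} and the corollaries in Section \ref{sec-slices}. Three elementary verifications are postponed to Section \ref{sec-tech}.

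\section{Preliminary material}\label{sec-prelim}

\subsection{The complex hyperbolic plane}

See \cite{Go} and Section 2 of \cite{PW} for details. We use the Hermitian form
$$
\la{\bf x},{\bf y}\ra=x_1\overline y_3+x_2\overline y_2+x_3\overline y_1
$$
on $\C^3$. The negative lines form $\HdC$ and the null lines form $\partial\HdC$. Let $q_\infty$ be the point with lift $\bq_\infty=[1,0,0]^T$. Every other point $q$ of $\HdC\cup\partial\HdC$ has \emph{horospherical coordinates} $(z,t,u)\in\C\times\R\times\R_{\ge0}$, defined by the lift
$$
\bq=\bigl[-|z|^2-u+it,\ (1+i)z,\ 1\bigr]^T.
$$
We have replaced the usual factor $\sqrt2$ by $1+i$, which only rotates the $z$-plane. Boundary points have $u=0$ and are written $[z,t]$. The \emph{Heisenberg translation}
$$
T_{[w,s]}=\begin{bmatrix}1&-(1-i)\overline w&-|w|^2+is\\0&1&(1+i)w\\0&0&1\end{bmatrix}
$$
acts by $(z,t,u)\longmapsto\bigl(w+z,\ s+t-2\,{\rm Im}(z\overline w),\ u\bigr)$.

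The \emph{Cygan distance} $|\la\bp,\bq\ra|^{1/2}$ is a metric on $\partial\HdC-\{q_\infty\}$, invariant under Heisenberg translations. The distance from $[0,0]$ to $[z,t]$ is $(|z|^4+t^2)^{1/4}$.

We use two descriptions of geometrical finiteness, whose equivalence is due to Bowditch \cite{Bow}. The first is that the quotient of the union of $\HdC$ and the domain of discontinuity consists of a compact set and finitely many standard cusps. The second is that finite subgroups have bounded order and that a uniform neighbourhood of the convex core has finite volume.

\subsection{Decision problems in groups}

\begin{lem}[Mihailova \cite{Mih}]\label{lem-mih}
Let $Q$ be the quotient of a finitely generated free group $F$ by relators $r_1,\ldots,r_k$. Then
$$
\Delta_Q=\bigl\{(g,h)\in F\times F\ :\ g=h\hbox{ in }Q\bigr\}
$$
is generated by the diagonal $\Delta$ and the elements $(r_j,1)$. Its index in $F\times F$ is the order of $Q$.
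\end{lem}

Higman's theorem \cite{Hi} states that a finitely generated group with a recursively enumerable set of relators embeds in a finitely presented group. We need the following standard consequence.

\begin{lem}\label{lem-higman}
Let $\cE$ be a recursively enumerable set of positive integers. There are a finitely presented group $Q$ and elements $a,b\in Q$ such that, for $n\ge1$, we have $[a^nb^2a^{-n},b^2]=1$ if and only if $n\in\cE$.
\end{lem}

\begin{proof}
Consider the group with generators $b_j$, $j\in\Z$, and relations $[b_j,b_k]=1$ for $|j-k|\in\cE$. If $n\notin\cE$, killing all generators except $b_0$ and $b_n$ gives a free group of rank two. Hence $b_n^2$ and $b_0^2$ commute exactly when $n\in\cE$. The semidirect product with $\Z$, acting by the shift, is
$$
\bigl\la a,b\ :\ [a^nba^{-n},b]=1\hbox{ for }n\in\cE\bigr\ra.
$$
Apply Higman's theorem to this group.
\end{proof}

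Finally, we use the Adian--Rabin theorem in the following form: no algorithm decides whether a finite presentation on two generators defines a finite group. See Section 3 of \cite{Mil}.

\section{Isometric spheres and their intersections}\label{sec-spheres}

\subsection{The generators}

Throughout, $\eps$ denotes a fourth root of unity and $T_\eps=T_{[\eps,0]}$. The matrices in \eqref{eq-gens} are $A=T_1$ and $B=T_i$. We have $A^mB^n=T_{[m+ni,-2mn]}$ and $[A,B]=ABA^{-1}B^{-1}=T_{[0,-4]}$. Therefore
\begin{equation}\label{eq-N}
N=\la A,B\ra=\bigl\{T_{[m+ni,t]}\ :\ m,n\in\Z,\ t\in 2mn+4\Z\bigr\}
\end{equation}
is the integer Heisenberg group. It is presented by the first two relations in \eqref{eq-pres}.

The involution $R$ is the geodesic symmetry about the point $(0,0,1)$ of $\HdC$. Let $\bp_0$ and $\bp_\eps$ be the lifts of $[0,0]$ and $[\eps,0]$. Then
\begin{equation}\label{eq-R}
R\bq_\infty=-\bp_0,\qquad R\bp_0=-\bq_\infty,\qquad R\bp_\eps=\bp_{-\eps}.
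\end{equation}
It follows that
\begin{equation}\label{eq-S}
T_\eps R:\quad \bq_\infty\longmapsto-\bp_\eps,\qquad \bp_\eps\longmapsto\bp_0,\qquad \bp_0\longmapsto-\bq_\infty.
\end{equation}
These three vectors form a basis of $\C^3$, and so $T_\eps R$ has order three.

\subsection{The spheres}

For $P\in N$, define
$$
\cB_P=\bigl\{q\in\HdC\cup\partial\HdC\ :\ |\la\bq,P\bp_0\ra|\le|\la\bq,\bq_\infty\ra|\bigr\}.
$$
Let $\cB_P^\circ$ be the subset where the inequality is strict, and $\cI_P$ the subset where equality holds. Thus $\cI_P$ is the isometric sphere of $PRP^{-1}$, and $\cB_P$ is the closed unit Cygan ball centred at $P[0,0]$. We use the subscript $0$ when $P=id$ and the subscript $\eps$ when $P=T_\eps$.

\begin{prop}\label{prop-inter}
\begin{enumerate}
\item If $\eps\neq\eps'$, then $\cB_\eps\cap\cB_{\eps'}\subset\cB_0^\circ$.
\item If $P\in N$ is neither the identity nor one of the $T_\eps$, then $\cB_0\cap\cB_P\subset\cB_\eps^\circ$ for some $\eps$.
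\item The point $[0,2]$ lies in none of the balls $\cB_P$.
\end{enumerate}
\end{prop}

The first part corresponds to the absence of triple intersections in Section 4.2 of \cite{PW}. We give a direct proof of the proposition in Section \ref{sec-proof-inter}.

\section{Applying the Poincar\'e polyhedron theorem}\label{sec-poincare}

\subsection{The Poincar\'e polyhedron theorem}

We use the theorem for coset decompositions, in the case where there are no ideal vertices. Let $D$ be an open polyhedron in $\HdC$ with smooth, locally finite facets. Suppose that $D$ is preserved by a discrete group $\Upsilon$, which acts freely on the set of sides and has finitely many orbits of facets.

A \emph{side pairing} assigns to each side $s$, equivariantly under $\Upsilon$, a map $g_s\in{\rm PU}(2,1)$ taking $s$ to a side $s^-$ and preserving the cell structure, with $g_{s^-}=g_s^{-1}$. One requires that $\overline D$ and $g_s^{-1}\overline D$ meet exactly in $s$ and cover a neighbourhood of its interior. Following a ridge under the side pairings until it returns to its $\Upsilon$-orbit gives its \emph{cycle transformation}. The \emph{cycle condition} asks that this map has finite order, and that the associated copies of $D$ tessellate a neighbourhood of the ridge and have the ridge as the intersection of their closures.

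\begin{theo}[Theorem 5.1 of \cite{PW}]\label{thm-poincare}
Suppose that $D$ has a side pairing satisfying the cycle condition at every ridge, and has no ideal vertices. Let $\Gamma$ be generated by $\Upsilon$ and the maps $g_s$. Then the $\Gamma$-images of $\overline D$ cover $\HdC$, and $gD\cap D=\emptyset$ for $g\in\Gamma-\Upsilon$. The group $\Gamma$ is discrete. It is presented by the relations of $\Upsilon$, the equivariance relations, the relations $g_{s^-}g_s=id$ and the cycle relations.
\end{theo}

\subsection{Application to the group $G$}

Let $D$ be the complement in $\HdC$ of the union of the balls $\cB_P$, $P\in N$. This family of balls is locally finite away from $q_\infty$. We take $\Upsilon=N$.

\begin{proof}[Proof of Theorem \ref{thm-G}]
The sides of $D$ are the sets $s_P=\cI_P\cap\overline D$, where closures are taken in $\HdC\cup\partial\HdC$. By Proposition \ref{prop-inter}(2),
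\begin{equation}\label{eq-side}
s_0=\bigl\{q\ :\ |\la\bq,\bq_\infty\ra|=|\la\bq,\bp_0\ra|\le|\la\bq,\bp_\eps\ra|\hbox{ for all }\eps\bigr\},
\end{equation}
and $s_0$ meets no balls other than $\cB_0$ and the four $\cB_\eps$. By Proposition \ref{prop-inter}(1), a point of $\cI_0$ lies in at most one $\cB_\eps$. Hence the ridges of $s_0$ are the four discs $r_\eps=\cI_0\cap\cI_\eps$, and they are pairwise disjoint, even on $\partial\HdC$. There are no edges and no ideal vertices.

We pair $s_P$ with itself by $PRP^{-1}$. By \eqref{eq-R} and \eqref{eq-side}, the map $R$ preserves $s_0$ and sends $r_\eps$ to $r_{-\eps}$. It exchanges the interior and the exterior of $\cI_0$. So this is a side pairing.

Since $T_\eps$ sends $(r_{-\eps},s_0,s_{-\eps})$ to $(r_\eps,s_\eps,s_0)$, the cycle transformation of $r_\eps$ is $T_\eps R$, which has order three. The ridge $r_\eps$ is the set where the three quantities
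$$
|\la\bq,\bq_\infty\ra|,\qquad|\la\bq,\bp_0\ra|,\qquad|\la\bq,\bp_\eps\ra|
$$
are equal. The polyhedron $D$ is contained in the set where the first is strictly the smallest, and coincides with this set near $r_\eps$. By \eqref{eq-S}, the map $T_\eps R$ permutes the three quantities cyclically. This gives the cycle condition.

The $N$-orbits of ridges are represented by $r_1$ and $r_i$, so Theorem \ref{thm-poincare} gives the presentation \eqref{eq-pres}. The local tessellations above also hold at ideal points of sides and ridges. Thus the ideal boundary of $D$, with $q_\infty$ removed, lies in the domain of discontinuity. It is non-empty by Proposition \ref{prop-inter}(3). Finally, the part of $\overline D-\{q_\infty\}$ with $u\le2$ is compact modulo $N$, and the remaining part is a horoball. So $G$ is geometrically finite.
\end{proof}

\begin{coro}\label{coro-wander}
The point $[0,2]$ has an open neighbourhood $\Omega_0$ in $\partial\HdC$ such that $g\Omega_0\cap\Omega_0=\emptyset$ for all non-trivial $g\in G$.
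\end{coro}

\begin{proof}
Choose an open neighbourhood of $[0,2]$ in $\HdC\cup\partial\HdC$ that misses all the balls $\cB_P$ and all its own non-trivial $N$-translates. If it met its image under $g$, the two open sets would meet inside $\HdC$. Then $gD\cap D\neq\emptyset$, so $g\in N$, and hence $g=id$.
\end{proof}

\subsection{Six real symmetries}\label{sec-sym}

Consider the commuting antiholomorphic involutions
$$
\sigma:(z,t,u)\longmapsto(i\overline z,-t,u),\qquad
\sigma':(z,t,u)\longmapsto(-i\overline z,-t,u).
$$
They fix $(0,0,1)$, and so commute with $R$. Moreover
\begin{equation}\label{eq-sigma}
\sigma A\sigma=B,\qquad\sigma'A\sigma'=B^{-1}.
\end{equation}
In particular they normalise $G$, and $\sigma\sigma'$ conjugates each of $A$ and $B$ to its inverse. The half turn $\sigma\sigma'$ preserves $D$ and is not in $N$, so it is not in $G$. Hence
$$
\widehat G=\la G,\sigma,\sigma'\ra=G\rtimes(\Z_2\times\Z_2).
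$$
Put $S=AR$, which has order three. For $c\in\Z_3$ define
$$
\iota_c=S^c\sigma S^{-c},\qquad\iota'_c=S^c\sigma'S^{-c},\qquad Z_c=S^{c+1}[A,B]S^{-c-1}.
$$
Let $\Lambda$ be the group generated by the six involutions $\iota_c$ and $\iota_c'$. Let $W=\Z_2*\Z_2*\Z_2$, with generators $\nu_0,\nu_1,\nu_2$.

\begin{prop}\label{prop-six}
\begin{enumerate}
\item The group $\Lambda$ has finite index in $\widehat G$, and $\iota_1\iota_0=AB^{-1}$.
\item Each $\iota_j$ commutes with $\iota'_j$. If $\{j,k,c\}=\Z_3$, then $(\iota_j\iota'_k)^2=Z_c^{\pm1}$, and both $\iota_j$ and $\iota_j'$ conjugate $Z_c$ to $Z_c^{-1}$.
\item There is a homomorphism $\Lambda\longrightarrow W\times W$ sending $\iota_c$ to $(\nu_c,1)$ and $\iota'_c$ to $(1,\nu_c)$.
\end{enumerate}
\end{prop}

\begin{proof}
The involution $R'=R\sigma\sigma'$ commutes with $\sigma$ and $\sigma'$, and $R'SR'=RA^{-1}=S^{-1}$. So $\la S,R'\ra$ is a finite group normalising $\Lambda$. Together with $\Lambda$ it generates $\widehat G$, so $\Lambda$ has finite index. From \eqref{eq-sigma} we find
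$$
\iota_1=A\sigma A^{-1}=AB^{-1}\sigma,\qquad\iota'_1=A\sigma'A^{-1}=AB\sigma'.
$$
This completes the first part, and also gives
$$
(\iota_1'\iota_0)^2=ABA^{-1}B^{-1}=Z_2,\qquad(\iota_1\iota_0')^2=AB^{-1}A^{-1}B=Z_2^{-1}.
$$
The maps $\sigma$ and $\sigma'$ invert $Z_2=T_{[0,-4]}$, while $A$ and $B$ commute with it. This proves the second part for $c=2$. The other cases follow by conjugating by $S$.

For the third part, consider the isometries $\tau(\xi)=\xi+1$, $\rho(\xi)=-1/\xi$ and $\nu(\xi)=-\overline\xi$ of the upper half plane. They satisfy $\rho^2=\nu^2=(\tau^{\pm1}\rho)^3=id$, $\nu\rho=\rho\nu$ and $\nu\tau\nu=\tau^{-1}$. By \eqref{eq-pres} and \eqref{eq-sigma}, there are homomorphisms on $\widehat G$ given by
$$
\pi:(A,B,R,\sigma,\sigma')\longmapsto(\tau,\tau^{-1},\rho,\nu,id),\qquad
\pi':(A,B,R,\sigma,\sigma')\longmapsto(\tau,\tau,\rho,id,\nu).
$$
We have $\pi(\iota'_c)=\pi'(\iota_c)=id$. Since $\tau\rho$ permutes $\infty,1,0$ cyclically, the maps $\pi(\iota_c)=\pi'(\iota_c')$ are the reflections in the three sides of the ideal triangle with these vertices. They generate a copy of $W$.
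\end{proof}

\section{The preimage of the diagonal}\label{sec-diag}

In this section we deduce Theorem \ref{thm-diag} from Proposition \ref{prop-six}. Fix a basis of $F$ containing $a$, and let $d$ be the distance in the corresponding Cayley tree.

\subsection{Coloured graphs}

A \emph{coloured graph} is a graph whose edges have colours in $\Z_3$, with exactly one edge of each colour at every vertex. The group $W$ acts on the right on its vertices: $\nu_c$ moves each vertex along its edge of colour $c$.

\begin{defi}\label{def-ear}
A \emph{long path of type $c$} is an embedded path with four edges, whose colours are, in order,
$$
c,\quad c+1,\quad c,\quad c+2.
$$
An \emph{ear} on a subgraph $\cU$ is a single edge or a long path, with distinct endpoints, that meets $\cU$ exactly in these endpoints. A subgraph \emph{grows from} $\cU$ if it is obtained from $\cU$ by successively adding finitely many ears.
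\end{defi}

The following graph will be constructed in Section \ref{sec-proof-graph}.

\begin{prop}\label{prop-graph}
There is a coloured graph $\cX$ with a free, colour preserving left action of $F$, and an $F$-invariant subgraph $\cX_0$ containing every vertex, with the following properties.
\begin{enumerate}
\item The vertex set is the disjoint union of the translates $g\cK$, $g\in F$, of a finite set $\cK$. We call these \emph{blocks}. Each block spans a connected subgraph of $\cX_0$. Distinct blocks $g\cK$ and $g'\cK$ are joined by an edge of $\cX_0$ if and only if $d(g,g')=1$.
\item If $d(g,g')=1$, the subgraph of $\cX_0$ spanned by $g\cK\cup g'\cK$ grows from the one spanned by $g'\cK$.
\item There are a vertex $o\in\cK$ and an integer $m\ge1$ with $o\cdot(\nu_1\nu_0)^m=ao$.
\end{enumerate}
\end{prop}

\subsection{The product graph}

Let $\cY$ be the following labelled graph. Its vertices are the pairs $(v,v')$ of vertices of $\cX$. For each edge $e$ of $\cX$, of colour $c$, and each vertex $v$, it has a \emph{horizontal} edge $e\times\{v\}$ labelled $\iota_c$ and a \emph{vertical} edge $\{v\}\times e$ labelled $\iota'_{-c}$. The change of sign is important. We call the subscript of the label the \emph{index} of the edge. Finally, at each vertex we attach three oriented \emph{loops}, labelled $Z_0$, $Z_1$ and $Z_2$.

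For subgraphs $\cU$ and $\cV$ of $\cX$, we write $\cU\times\cV$ for the corresponding subgraph of $\cY$, including all the loops at its vertices. Two edges of $\cX$ determine a \emph{square} in $\cY$, with two horizontal and two vertical sides. The \emph{label} of a path is the product, in order, of the labels along it; a loop traversed backwards contributes $Z_c^{-1}$.

By Proposition \ref{prop-six}(3), following labels defines a right action of $\Lambda$ on the vertices of $\cY$. The elements $Z_c$ act trivially by Proposition \ref{prop-six}(2). This action commutes with the free left action of $F\times F$, and it is transitive because $\cX$ is connected. Define
$$
L=\bigl\{\gamma\in\Lambda\ :\ (o,o)\cdot\gamma\in Fo\times Fo\bigr\},
$$
and put $\psi(\gamma)=(g,h)$ when $(o,o)\cdot\gamma=(go,ho)$. Then $L$ has finite index in $\Lambda$, and $\psi$ is a homomorphism onto $F\times F$. The subgroup $\psi^{-1}(\Delta)$ consists of the labels of the paths from $(o,o)$ to the vertices $(go,go)$.

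\begin{defi}
Let $\cY'\subset\cY''$ be subgraphs of $\cY$. We say that $\cY'$ \emph{carries} $\cY''$ if, for every path in $\cY''$ with endpoints in $\cY'$, there is a path in $\cY'$ with the same endpoints and the same label.
\end{defi}

This relation is transitive and passes to increasing unions. We will enlarge subgraphs by the following four \emph{moves}. An edge, loop or vertex is \emph{present} if it lies in the current subgraph.
\begin{enumerate}
\item[(M0)] Add a new vertex, together with one edge joining it to a present vertex.
\item[(M1)] Add the fourth side of a square with three sides present. If the horizontal and vertical indices $j,k$ are different, we require that the loop $Z_c$ is present at some corner, where $\{j,k,c\}=\Z_3$.
\item[(M2)] Add the loop $Z_c$ at one end of a present edge of index different from $c$, provided that $Z_c$ is present at the other end.
\item[(M3)] Add the loop $Z_c$ at a corner of a square whose four sides are present and have indices $j,k$, where $\{j,k,c\}=\Z_3$.
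\end{enumerate}

\begin{lem}\label{lem-moves}
A subgraph of $\cY$ carries every subgraph obtained from it by moves.
\end{lem}

\begin{proof}
In (M0), a path can only cross the new edge by going there and back, which does not affect its label. For the other moves, it is enough to find a path in the old subgraph with the same endpoints and label as the new edge or loop. By Proposition \ref{prop-six}(2), the label of the circuit around a square, read from any corner, is trivial if $j=k$ and is $Z_c^{\pm1}$ otherwise. This deals with (M1) and (M3). For (M2), the label of the edge conjugates $Z_c$ to its inverse.
\end{proof}

The next proposition is the reason for the pattern of colours in Definition \ref{def-ear}. It is proved in Section \ref{sec-proof-rect}.

\begin{prop}\label{prop-rect}
Let each of $I$ and $J$ be either an edge with distinct endpoints or a long path in $\cX$. Then the rectangle $I\times J$ is obtained by moves from its frame $(\partial I\times J)\cup(I\times\partial J)$.
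\end{prop}

\subsection{Finite generation}

For $n\ge1$, let $\cY_n$ be the subgraph of $\cX_0\times\cX_0$ spanned by the sets $g\cK\times h\cK$ with $d(g,h)\le n$, loops included. It is invariant under $\Delta$, with finite quotient.

\begin{lem}\label{lem-stairs}
For every $n\ge1$, the graph $\cY_n$ carries $\cX_0\times\cX_0$.
\end{lem}

\begin{proof}
It suffices to show that $\cY_n$ carries $\cY_{n+1}$. Suppose $d(g,h)=n+1$, and let $g'$ and $h'$ be the neighbours of $g$ and $h$ respectively on the geodesic between them. Let $\cU_0\subset\cU$ be the subgraphs of $\cX_0$ spanned by $g'\cK$ and by $g\cK\cup g'\cK$. Define $\cV_0\subset\cV$ in the same way from $h'$ and $h$. Then
\begin{equation}\label{eq-corner}
(\cU\times\cV)\cap\cY_n=(\cU_0\times\cV)\cup(\cU\times\cV_0).
\end{equation}
Replacing $g$ or $h$ by any other neighbour increases their distance to $n+2$. By Proposition \ref{prop-graph}(1), every edge of $\cY_{n+1}$ meeting $g\cK\times h\cK$ therefore lies in $\cU\times\cV$. So $\cY_{n+1}$ is the union of $\cY_n$ and the graphs $\cU\times\cV$ for the various pairs $(g,h)$, and these graphs are pairwise disjoint outside $\cY_n$. It is enough to obtain each of them from \eqref{eq-corner} by moves.

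By Proposition \ref{prop-graph}(2), $\cU$ grows from $\cU_0$ by ears $I_1,\ldots,I_p$, and $\cV$ grows from $\cV_0$ by ears $J_1,\ldots,J_q$. Add the rectangles $I_j\times J_k$ to \eqref{eq-corner} in lexicographic order. Each rectangle meets the graph built so far exactly in its frame, and so can be added by moves, by Proposition \ref{prop-rect}. At the end we have all of $\cU\times\cV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-diag}]
For each edge $e$ of $\cX$ not in $\cX_0$, choose an endpoint $v_e$, equivariantly under $F$. Let $\mathcal M$ be the set of edges $e\times\{v_e\}$ and $\{v_e\}\times e$. It consists of finitely many $\Delta$-orbits, so we can choose $n$ such that the endpoints of these edges all lie in $\cY_n$.

The graph $(\cX_0\times\cX_0)\cup\mathcal M$ contains all vertices and loops of $\cY$. Since $\cX_0$ is connected, repeated use of (M1) adds every edge $e\times\{v\}$ and $\{v\}\times e$ to it. So this graph carries $\cY$. By Lemma \ref{lem-stairs}, it follows that $\cY_n\cup\mathcal M$ carries $\cY$.

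Hence $\psi^{-1}(\Delta)$ consists of the labels of the paths in $\cY_n\cup\mathcal M$ from $(o,o)$ to its $\Delta$-orbit. It is therefore a homomorphic image of the fundamental group of the finite graph $\Delta\backslash(\cY_n\cup\mathcal M)$, and so is finitely generated.

Finally, $U=(\iota_1\iota_0)^m=(AB^{-1})^m$ satisfies $(o,o)\cdot U=(ao,o)$ by Proposition \ref{prop-graph}(3).
\end{proof}

\section{The slices}\label{sec-slices}

\subsection{From membership to discreteness}

\begin{prop}\label{prop-pingpong}
There are matrices $Y_1,Y_2\in{\rm SU}(2,1;\Q(i))$ with the following properties. Let $H$ be any subgroup of $G$, let $C\in G$, and put $\Gamma=\la H,Y_1\ra$.
\begin{enumerate}
\item The group $\Gamma$ is discrete.
\item If $C\notin H$, then $\la\Gamma,CY_2C^{-1}\ra$ is discrete, is isomorphic to $\Gamma*\Z$, and has non-empty domain of discontinuity.
\item If $C\in H$, then $\la\Gamma,CY_2C^{-1}\ra$ contains an elliptic element of infinite order.
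\end{enumerate}
\end{prop}

\begin{proof}
Let $\Omega_0$ be as in Corollary \ref{coro-wander}. Choose disjoint non-empty open subsets $O$ and $O'$ of $\Omega_0$ with $[0,2]\in O$. For a large integer $j$, the map $\Theta=T_{[0,2]}RT_{[0,j]}$ sends both $q_\infty$ and $[0,0]$ into $O$. The complement of $\Theta^{-1}O$ in $\partial\HdC$ therefore lies between two Cygan spheres centred at $[0,0]$. Let $k$ be an integer greater than the ratio of their radii. Put $\mu=(3+4i)/5$ and
$$
Y_1=\Theta\,{\rm diag}\bigl(k,1,k^{-1}\bigr)\,\Theta^{-1},\qquad
Y_2=\Theta\,{\rm diag}\bigl(k\mu,\overline\mu^2,k^{-1}\mu\bigr)\,\Theta^{-1}.
$$
Both diagonal matrices multiply the Cygan distance from $[0,0]$ by $k$. So every non-zero power of $Y_1$ or $Y_2$ maps the complement of $O$ into $O$. Since $\mu$ has modulus one and is not a root of unity, $Y_1^{-1}Y_2$ is elliptic of infinite order. This proves the third part.

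Suppose that $C\notin H$. Put $X_1=Y_1$, $O_1=O$ and $X_2=CY_2C^{-1}$, $O_2=CO$. Non-zero powers of $X_j$ map the complement of $O_j$ into $O_j$. By Corollary \ref{coro-wander}, the sets $hO'$, $hO_1$, $hO_2$, for $h\in H$, are pairwise disjoint.

An element of the free product $H*\la X_1\ra*\la X_2\ra$ that is not in $H$ has the form
$$
\gamma=h_0X_{j_1}^{m_1}h_1\cdots X_{j_l}^{m_l}h_l,
$$
where $l\ge1$, the exponents are non-zero, and $h_s\neq id$ whenever $j_s=j_{s+1}$. Applying the factors from right to left, we see that $\gamma O'\subset h_0O_{j_1}$. Hence every non-trivial element of the free product moves $O'$ off itself. The free product is therefore faithfully and discretely represented, and $O'$ lies in its domain of discontinuity. This proves the second part. The same argument without $X_2$ proves the first.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm-main}]
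Let $Q$, $a$ and $b$ be given by Lemma \ref{lem-higman}. Write $Q$ as the quotient, by finitely many relators, of a free group $F$ with a finite basis containing $a$ and $b$. Let $L$, $\psi$ and $U$ be given by Theorem \ref{thm-diag}.

By Lemma \ref{lem-mih}, the group $\psi^{-1}(\Delta_Q)$ is generated by $\psi^{-1}(\Delta)$ and finitely many other elements. It is therefore finitely generated, and so is its finite index subgroup
\begin{equation}\label{eq-H}
H=G\cap\psi^{-1}(\Delta_Q).
\end{equation}
Choose an element of $L$ with image $(b,1)$, and let $V$ be its square. Then $V\in G$, because $\widehat G/G$ has exponent two.

As $U$ is unipotent, $U^\lambda=\exp(\lambda\log U)$ has entries in $\Q(i)[\lambda]$ and lies in ${\rm SU}(2,1)$ for real $\lambda$. The same is true of
$$
C(\lambda)=\bigl[U^\lambda VU^{-\lambda},V\bigr].
$$
For an integer $n\ge1$ we have $C(n)\in G\cap L$ and
$$
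\psi\bigl(C(n)\bigr)=\bigl([a^nb^2a^{-n},b^2],1\bigr).
$$
Thus $C(n)\in H$ if and only if $n\in\cE$. By Proposition \ref{prop-pingpong}, the slice defined by $\Gamma=\la H,Y_1\ra$ and $X(\lambda)=C(\lambda)Y_2C(\lambda)^{-1}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-main}]
Take $\cE$ recursively enumerable but not recursive. The first part is immediate. For the second, note that one can decide whether a matrix over $\Q(i)$ is elliptic of infinite order, from its minimal polynomial. If the second part failed for some computable $f$, we could decide whether $n\in\cE$ by testing all words of length at most $f(n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-lattice}]
For the first part, take the group \eqref{eq-H} for the same set $\cE$.

For the second part, fix $F$ of rank two, together with $L$, $\psi$ and a finite generating set of $\psi^{-1}(\Delta)$. Given a finite presentation of a quotient $Q$ of $F$, Lemma \ref{lem-mih} gives generators of $\psi^{-1}(\Delta_Q)$. Schreier's method, applied to the map to $\widehat G/G$, then computes generators of the group $H$ in \eqref{eq-H}.

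This group contains $G\cap\ker\psi$, which is normal in $G\cap L$ and is infinite, as it contains $Z_2$. Therefore $H$ has the same limit set as $G$. Since $G$ is geometrically finite, the volume criterion shows that $H$ is geometrically finite if and only if it has finite index in $G$. By Lemma \ref{lem-mih}, this happens if and only if $Q$ is finite. The result follows from the Adian--Rabin theorem.
\end{proof}

\section{Technicalities}\label{sec-tech}

\subsection{Intersections of balls: proof of Proposition \ref{prop-inter}}\label{sec-proof-inter}

For $q=(z,t,u)$, put $\zeta=|z|^2+u-it$. Then
$$
\la\bq,\bq_\infty\ra=1,\qquad\la\bq,\bp_0\ra=-\zeta,\qquad\la\bq,\bp_\eps\ra=-(\zeta+1)+2z\overline\eps.
$$
Suppose that $q\in\cB_\eps\cap\cB_{\eps'}$ with $\eps\neq\eps'$. Then $\eps(\zeta+1)$ and $\eps'(\zeta+1)$ both lie within distance $1$ of $2z$, and so
$$
|\zeta+1|\le\frac{2}{|\eps-\eps'|}\le\sqrt2.
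$$
In other words, $|\zeta|^2\le1-2\,{\rm Re}(\zeta)$. If ${\rm Re}(\zeta)>0$, then $|\zeta|<1$. Otherwise $z=0$ and $\zeta$ is purely imaginary, so that $q\in\cB_\eps$ gives $|\zeta+1|\le1$ and hence $\zeta=0$. In both cases $q\in\cB_0^\circ$. This proves the first part.

For the second part, we may suppose that $\cB_0$ meets $\cB_P$, where $P=T_{[w,s]}$. If $(z,t,u)$ lies in both balls, then so does $(z,t,0)$. The triangle inequality for the Cygan metric gives $|w|^4+s^2\le16$. By \eqref{eq-N}, and since $P$ is not $id$ or $T_\eps$, the point $[w,s]$ is one of
$$
[0,\pm4],\qquad[2\eps,0],\qquad[\pm1\pm i,\pm2].
$$
The first case does not occur, because $|t|\le1$ on $\cB_0$, whereas $|t\mp4|\le1$ on $\cB_P$. The remaining twelve maps $P$ are exactly the products $T_\eps T_{\eps'}$ with $\eps'\neq-\eps$. For these, the first part gives
$$
\cB_0\cap\cB_P=T_\eps\bigl(\cB_{-\eps}\cap\cB_{\eps'}\bigr)\subset T_\eps\cB_0^\circ=\cB_\eps^\circ.
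$$

Finally, the fourth power of the distance from $[0,2]$ to a centre $[w,s]$ is $|w|^4+(s-2)^2$. By \eqref{eq-N}, either $|w|^2\ge2$ or $s\in4\Z$, so this number is at least $4$. \qed

\subsection{The graph $\cX$: proof of Proposition \ref{prop-graph}}\label{sec-proof-graph}

We build the quotient $F\backslash\cX$ from small pieces. A \emph{free half-edge} of colour $c$ is a vertex that does not yet have an edge of colour $c$. Two free half-edges of the same colour can be joined to form an edge. In the pieces below, each vertex has at most one free half-edge.

\paragraph{Hexagons.}
Take a cycle $x_1x_2x_3x_4x_5x_6$, and colour its edges as follows:
$$
\begin{array}{c|c|c|c|c|c}
x_1x_2&x_2x_3&x_3x_4&x_4x_5&x_5x_6&x_6x_1\\ \hline
1&0&1&2&0&2
\end{array}
$$
The free half-edges at $x_1,\ldots,x_6$ have colours $0,2,2,0,1,1$. Call $\{x_1,x_3\}$ the \emph{first pair} and $\{x_4,x_2\}$ the \emph{second pair}.

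Suppose that $x_1$ and $x_3$ are joined to distinct vertices $y$ and $y'$ of a graph disjoint from the hexagon. Then $y\,x_1x_2x_3\,y'$ has colours $0,1,0,2$, and $x_1x_6x_5x_4x_3$ has colours $2,0,2,1$. These are long paths, so the hexagon can be added to that graph by two ears. The same holds for the second pair, using $y\,x_4x_3x_2\,y'$ and $x_4x_5x_6x_1x_2$.

\paragraph{Cells.}
Take three hexagons, with colours shifted by $0$, $1$ and $2$. The three first pairs form the \emph{first inlet}, and the three second pairs form the \emph{second inlet}. Each inlet has two free half-edges of each colour. Outside the inlets there are also two free half-edges of each colour.

Attach to these last six half-edges three long paths, one of each type. A long path of type $c$ uses half-edges of colours $c$ and $c+2$, and its interior vertices provide new ones of colours $c+2$, $c+2$ and $c+1$. So the number of free half-edges of each colour increases by one. The three paths join the three hexagons in pairs, and so the graph is now connected.

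Repeat this operation twice, each time using two half-edges of each colour outside the inlets. We call the result a \emph{cell}. Outside its inlets it has five free half-edges of each colour. Divide these into a \emph{first outlet} and a \emph{second outlet}, each with two half-edges of each colour, and three \emph{spare} half-edges.

By construction, if either inlet of a cell is joined to six distinct vertices of a graph disjoint from the cell, then the whole cell can be added to that graph by ears.

\paragraph{Blocks.}
Take one cell $\cC_s$ for each element $s$ of the basis of $F$ and for each inverse of such an element. Arrange these cells in a cyclic order. We now join half-edges, giving each oriented edge a weight in $F$; reversing the orientation inverts the weight. Edges inside a cell have weight $1$.
\begin{enumerate}
\item[(a)] Join the first outlet of each cell to the first inlet of the next, by edges of weight $1$.
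\item[(b)] Join the second outlet of $\cC_s$ to the second inlet of $\cC_{s^{-1}}$, by edges of weight $s$.
\item[(c)] The number of cells is even, so we can join the spare half-edges of colour $1$ in pairs, and likewise those of colour $2$, with weight $1$. Choose a vertex $\overline o$ with a spare half-edge of colour $0$, and follow the colours $1,0,1,0,\ldots$ from it. This path is embedded, and ends at another vertex with a spare half-edge of colour $0$. Join this vertex to $\overline o$, choosing the weight so that the product of the weights around the resulting circuit is $a$. Join the other spare half-edges in pairs, with weight $1$.
\end{enumerate}
We obtain a finite coloured graph $\overline\cX$. Let $\cX$ have vertices $(g,v)$, where $g\in F$ and $v$ is a vertex of $\overline\cX$. For each edge from $v$ to $v'$ of weight $f$, and each $g\in F$, join $(g,v)$ to $(gf,v')$ by an edge of the same colour. The group $F$ acts by left multiplication. Let $\cX_0$ be obtained by omitting the edges coming from (c), let $\cK$ be the set of vertices $(1,v)$, and let $o=(1,\overline o)$.

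The first property in Proposition \ref{prop-graph} follows from (a) and (b), and the third from (c). For the second, write $g=g's$. By (b), the second inlet of the cell $\cC_{s^{-1}}$ in the block $g\cK$ is joined to the block $g'\cK$. So this cell can be added by ears. By (a), we can then add the other cells of $g\cK$ in cyclic order, using their first inlets. All vertices of both blocks are now present, and each remaining edge is itself an ear. \qed

\subsection{Filling a rectangle: proof of Proposition \ref{prop-rect}}\label{sec-proof-rect}

If $I$ or $J$ is a single edge, then the frame contains every vertex and every loop of the rectangle. The missing edges are added one after another by (M1).

Suppose now that $I$ and $J$ are both long paths. The moves are unchanged if the same constant is added to all indices and to the subscripts of all loops. We may therefore assume that the horizontal indices are
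$$
0,\quad1,\quad0,\quad2.
$$
Because of the change of sign in the definition of $\cY$, the vertical indices are
$$
k,\quad k+2,\quad k,\quad k+1
$$
for some $k\in\Z_3$.

Number the rows of the rectangle from $0$ to $4$, and likewise the vertices in each row. Call a row \emph{full} if all its vertices, edges and loops are present. Call it \emph{almost full} if everything is present except for the loops $Z_0$ at the vertices $1$ and $2$. In the frame, the rows $0$ and $4$ are full.

\paragraph{Passing to a new row.}
Suppose that a full row is adjacent to a row whose three interior vertices are not yet present, and let $j$ be the vertical index between them. We claim that the new row can be made full if $j\neq0$, and almost full if $j=0$.

First add the three missing vertical edges by (M0), and then the four horizontal edges of the new row by (M1). For $c\neq j$, use (M2) to carry the loops $Z_c$ across the vertical edges. It remains to add the loops $Z_j$. These are present at the vertices $0$ and $4$ of the new row, and (M2) carries them along horizontal edges of index different from $j$.
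\begin{itemize}
\item If $j=2$, we reach the vertices $1$, $2$ and $3$ from the vertex $0$.
\item If $j=1$, we reach the vertex $1$ from $0$, and the vertices $3$ and $2$ from $4$.
\item If $j=0$, we reach the vertex $3$ from $4$.
\end{itemize}
This proves the claim.

\paragraph{The case $k\neq0$.}
Exactly one of the vertical indices is $0$. Working towards the corresponding strip from row $0$ and from row $4$, we make every row full. The three missing vertical edges in this strip are then added by (M1).

\paragraph{The case $k=0$.}
The vertical indices are $0,2,0,1$. From row $4$ we make row $3$ full, and from row $3$ we make row $2$ almost full. From row $0$ we make row $1$ almost full. There remain three vertical edges between the rows $1$ and $2$, and four loops $Z_0$.

This strip has vertical index $2$, so its four squares have indices
$$
(0,2),\qquad(1,2),\qquad(0,2),\qquad(2,2).
$$
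All the loops $Z_1$ are present. We may therefore apply (M1) to the first square, then to the fourth, and then to the third. This adds the three missing vertical edges. The second square now has all four sides present, so (M3) adds the loops $Z_0$ at its corners. These are precisely the four missing loops. \qed

\end{document}
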